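\documentclass[leqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Sch{{\mathcal S}}
\def\O{\mathcal O}
\def\E{\mathcal E}
\def\Ret{\mathcal R}
\def\<{\langle}
\def\>{\rangle}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\d{\partial}
\def\eps{\varepsilon}
\def\si{\sigma}
\def\om{\omega}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Loss of uniqueness for NLS]{Loss of uniqueness after blow-up for
supercritical nonlinear Schr\"odinger equations}
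\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smooth solutions of the energy-supercritical defocusing Schr\"odinger equation
may blow up, and can always be continued as weak solutions. We prove that the
continuation need not be unique. In dimension $24$ and in every large even
dimension, for all large odd powers, some Schwartz datum gives rise to a
continuum of solutions which are continuous in the energy space, conserve mass
and energy, and are smooth except at one time. The blow-up occurs on a union of
tori. The waves emitted by these tori focus at one point, where they sustain a
periodic state which is unstable by parametric resonance.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the Cauchy problem
\begin{equation}\label{eq:nls}
 i\d_t\psi+\frac12\Delta\psi=|\psi|^{2\si}\psi,\quad x\in\R^n\quad;\quad
 \psi_{\mid t=0}=\varphi,
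\end{equation}
where $\si$ is a positive integer. Smooth solutions conserve the mass
$\|\psi\|_{L^2}^2$ and the energy
\[
 E(\psi)=\frac12\int|\nabla\psi|^2+\frac1{\si+1}\int|\psi|^{2\si+2}.
\]
The problem is locally well posed in $H^s$ for $s\ge s_c=n/2-1/\si$ \cite{CW}.
We are interested in the energy-supercritical case $s_c>1$. There, Alazard and
Carles \cite{AC} proved a loss of regularity analogous to the one found by
Lebeau \cite{Lebeau} for waves: Schwartz data tending to zero in the energy
space can generate, in vanishing times, solutions which are unbounded in $H^k$
for all $k>1$. See also \cite{CG}.

Continuous dependence on the data is therefore lost. This leaves a more basic
question: does a smooth datum determine the solution? It does as long as a
smooth solution exists \cite{Struwe}. However, Merle, Rapha\"el, Rodnianski and
Szeftel \cite{MRRS} showed that smooth solutions can blow up, and further
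examples are given in \cite{CGSS,BCGS,OAI}. We prove that uniqueness can fail
from the blow-up time on.

\begin{theorem}\label{theo:main}
Let $n=24$, or let $n$ be even and sufficiently large. For every sufficiently
large integer $\si$, there exist $\varphi\in\Sch(\R^n)$, times $0<T<T'$, and a
continuum of distinct solutions
\[
 \psi\in C\big([0,T'];H^1\cap L^{2\si+2}(\R^n)\big)
\]
to \eqref{eq:nls} with the following properties.
\begin{enumerate}
\item They coincide on $[0,T]$, belong to $C([0,T[;\Sch(\R^n))$, and satisfy
$\|\psi(t)\|_{L^\infty}\approx(T-t)^{-1/(2\si)}$ as $t\uparrow T$.
\item Each of them is $C^\infty$ on $]T,T']\times\R^n$, and belongs to
$C(]T,T'];L^\infty)$.
\item Each of them has constant mass and constant energy on $[0,T']$.
\end{enumerate}
\end{theorem}

To our knowledge, this is the first example of non-uniqueness from smooth data
for \eqref{eq:nls} among solutions which conserve the energy. There is no
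forcing term and no potential.
\smallbreak

The closest result is due to Dahne and \v Sver\'ak \cite{DS}, for the focusing
cubic complex Ginzburg--Landau equation on $\R^3$. They obtain two continuations
of a self-similar blow-up, from a smooth datum which is not in $L^2$. Their
computer-assisted proof follows the scenario of Jia and \v Sver\'ak \cite{JS}
(see also \cite{ABC}), in which the forward self-similar solution issued from
the singularity is unstable. We also end with an unstable manifold, but its
origin is different. Our forward self-similar solution is almost linear. The
instability takes place at a positive distance from the blow-up set, on the
spatial scale $t-T$ instead of $\sqrt{t-T}$.
\smallbreak

The idea is to use the singularity as a source of high frequencies. Just after
the blow-up, waves of frequency $1/(t-T)$ have already travelled a distance of
order one. If the blow-up occurs on a torus of dimension $n/2$, they focus at
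its centre with an amplitude which is exactly critical for the nonlinearity.
With many concentric tori, we can prescribe the field near the centre almost at
will. We choose it so that it acts on perturbations like a cavity containing a
parametric amplifier.

\begin{remark}
Several ingredients are borrowed. The blow-up profile is the large-power profile
with a flat core introduced in \cite{OAI} in dimension twelve. We include a
construction, since we need a bound on its tail as well as other dimensions.
For $n=24$ we use one computer-assisted fact from \cite{OAI} (see
Lemma~\ref{lem:match}); for large $n$ we use none. Placing a singularity along a
submanifold goes back to \cite{Raphael}, and solving backward from the blow-up
time is as in \cite{BW}. Focusing of short waves is the mechanism of dispersive
blow-up \cite{BS}, and caustics of critical strength are studied in
\cite{Carles}.
\end{remark}

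We finally state the consequence for the solutions considered in \cite{AC}.

\begin{definition}
A global weak solution is a distributional solution $\psi$ of \eqref{eq:nls},
continuous from $\R$ to $L^2$ and weakly continuous from $\R$ to
$H^1\cap L^{2\si+2}$, whose mass is constant and whose energy never exceeds
$E(\varphi)$.
\end{definition}

Such solutions exist for all data in the energy space \cite{GV}. For their
uniqueness in the energy-critical case, see \cite{CHS}. Using \cite{GV} to
extend the solutions of Theorem~\ref{theo:main} outside $[0,T']$, we get:

\begin{corollary}
For $n$ and $\si$ as in Theorem~\ref{theo:main}, there is
$\varphi\in\Sch(\R^n)$ for which \eqref{eq:nls} has uncountably many global weak
solutions.
\end{corollary}

\section{Reduction of the problem}\label{sec:reduc}

From now on $n=2m$, $a=1/\si$, and $\si$ is large in terms of $m$. We set
$F(z)=|z|^{2\si}z$. Its real differential $F'(z)$ has norm $(2\si+1)|z|^{2\si}$.
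We translate time so that the blow-up occurs at $t=0$. The notation
$\lesssim t^{p-}$ means $\lesssim t^{p'}$ for every $p'<p$.

We start from two self-similar solutions in dimension $m$.

\begin{proposition}\label{prop:profile}
Let $m=12$, or let $m$ be large. There is $\delta>0$ such that for all large
$\si$ one can find $b\in\,]0,2[$, $c\ne0$, $K\ne0$, and smooth radial functions
$Q_\pm$ on $\R^m$ with the following properties. With $\nu=-a+2ib$, the
functions
\[
 U_0^\pm(t,X)=|t|^{\nu/2}Q_\pm\big(X/\sqrt{|t|}\big)
\]
solve $i\d_tU+\frac12\Delta U=F(U)$ for $\pm t>0$. At infinity, in the sense of
\S\ref{sec:infty},
\[
 Q_-\sim cr^\nu+\sum_{j\ge1}c_jr^{\nu-2j}\quad;\quad
 Q_+\sim cr^\nu+Ke^{ir^2/2}r^{-m-\nu}+(\text{terms of order}\le-a-2).
\]
Moreover $|Q_+|\le(1-\delta)\<r\>^{-a}$.
\end{proposition}

Write $x=(x_1,\dots,x_m)\in(\R^2)^m$, with polar coordinates
$(r,\theta)\in\R_+^m\times\T^m$. For $R\in\,]0,\infty[^m$, the points
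$z(R,\vartheta)$ with polar coordinates $(R,\vartheta)$ form a torus of
dimension and codimension $m$. We will place $U_0^\pm$ in the normal variables
$X=r-R$. For $t>0$, the term containing $K$ is a wave of frequency $1/t$ and
amplitude $t^{m/2-a}$. By focusing at the origin it gains a factor $t^{-m/2}$,
and reaches the size $t^{-a}$ on a ball of radius $t$. This suggests setting
\begin{equation}\label{eq:lens}
 \psi(t,x)=t^\nu e^{i|x|^2/2t}V(s,y),\qquad s=-\frac1t,\quad y=\frac xt .
\end{equation}
We keep the notation $t=1/|s|$. One has
$(i\d_t+\frac12\Delta)\psi-F(\psi)=t^{\nu-2}e^{i|x|^2/2t}(\mathcal LV-F(V))$, so
\eqref{eq:nls} becomes
\begin{equation}\label{eq:V}
 \mathcal LV=F(V),\qquad \mathcal L=i\d_s+\frac12\Delta+i\frac{m+\nu}{|s|}.
\end{equation}
As $s\to-\infty$ we recover the original equation, driven by the waves coming
from the tori. We now describe these waves.

Let $L\ge1$ be an integer. A function is \emph{$L$-odd} if it changes sign under
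the rotation of angle $\pi/L$ in the first plane. For $\ell\in\Z^m$, let
\[
 B_{R,\ell}(s,y)=\frac{e^{-i|R|^2s/2}}{(2\pi)^m}\int_{\T^m}
 e^{-iy\cdot z(R,\vartheta)+i\ell\cdot\vartheta}d\vartheta
 =e^{-i|R|^2s/2+i\ell\cdot\theta}\prod_{j=1}^m(-i)^{\ell_j}J_{\ell_j}(R_j|y_j|).
\]
A \emph{configuration} is a finite set of triples $(R,\ell,\alpha)$, where the
vectors $R\in\,]0,\infty[^m$ are pairwise non-proportional, $\ell_1$ is an odd
multiple of $L$, and $|\alpha|=1$. Its \emph{incoming wave} is
\[
 V_{\rm in}=\sum\alpha\,\gamma(R)B_{R,\ell},\qquad
 \gamma(R)=K(2\pi/i)^{m/2}R_1\cdots R_m|R|^{-m-\nu}.
\]
Finally, let $\Ret f(s)=-i\int_{-\infty}^se^{i(s-s')\Delta/2}f(s')ds'$.

\begin{theorem}\label{theo:limit}
Let $\eps>0$. There exist $L$, a configuration, $\om,\mu>0$, and a smooth
$L$-odd function $\Psi(s,y)=e^{-i\om s}\Phi(\mu s,y)$, where $\Phi$ is
$2\pi$-periodic in its first variable, such that:
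\begin{enumerate}
\item $\Psi=V_{\rm in}+\Ret F(\Psi)$, and
$|\d_y^\beta\Psi|\lesssim\<y\>^{-1/2}$ for all $\beta$.
\item There is a bounded weight $\varrho=\varrho(|y_1|)$ with
$\varrho^2\ge|\Psi|^{2\si}+\<y_1\>^{-3}$, such that on $L$-odd functions
\[
 \big\|\varrho\,(-\tfrac12\Delta-z)^{-1}\varrho\big\|_{L^2\to L^2}\le\eps,
 \quad\forall z\in\C\setminus\R.
\]
\item The period map $\mathbf U$ of the real-linear equation
\begin{equation}\label{eq:lin}
 i\d_sw+\tfrac12\Delta w+\om w=F'\big(\Phi(\mu s)\big)w
\end{equation}
on $L^2(\R^n)$ has a complex eigenvalue of modulus larger than $1$.
\end{enumerate}
\end{theorem}

Thus $\Psi$ is stable among $L$-odd functions, and unstable in the whole space.
The first property allows us to reach it from smooth data.

\begin{theorem}\label{theo:reach}
Let $\Psi$ be as above, with $\eps$ small in terms of $\si$. There exist $t_0>0$,
a solution
\[
 \psi\in C([-t_0,0[;\Sch)\cap C([-t_0,0];H^1\cap L^{2\si+2})
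\]
of the equation in \eqref{eq:nls} with $\|\psi(t)\|_{L^\infty}\approx|t|^{-a/2}$,
and a solution $V\in C(]-\infty,-1/t_0];H^\infty)$ of \eqref{eq:V}, such that:
\begin{enumerate}
\item $V(s)-\Psi(s)\to0$ in $W^{k,\infty}$ as $s\to-\infty$, for all $k$.
\item Let $\widetilde V\in C(]-\infty,S];H^\infty)$ solve \eqref{eq:V}, with
$\widetilde V-V$ decaying exponentially in $H^{m+1}$ as $s\to-\infty$. Then the
function associated to $\widetilde V$ by \eqref{eq:lens} is continuous with
values in $H^1\cap L^{2\si+2}$, and tends to $\psi(0)$ in this space as
$t\downarrow0$.
\end{enumerate}
\end{theorem}

Proposition~\ref{prop:profile} is proved in \S\ref{sec:profile},
Theorem~\ref{theo:limit} in \S\ref{sec:limit}, and Theorem~\ref{theo:reach} in
\S\ref{sec:tori}--\ref{sec:end}. The instability of $\Psi$ then provides many
functions $\widetilde V$.

\section{Self-similar profiles}\label{sec:profile}

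\subsection{Expansions at infinity}\label{sec:infty}
The equation for $Q_\pm$ is
\begin{equation}\label{eq:Q}
 \Delta Q\pm i(\nu-r\d_r)Q=2F(Q).
\end{equation}
An \emph{expansion} is a formal linear combination of terms
$e^{ikr^2/2}r^z(\log r)^p$, $k\in\Z$, with finitely many terms in each
half-plane $\RE z\ge C$. Asymptotic expansions are always understood to be
differentiable term by term. An expansion is \emph{non-oscillating} if only $k=0$
occurs. The \emph{order} of a term is
\[
 \RE z+(m-2a)\min(|k|,2).
\]
The order of a product is at most the sum of the orders.

The operator $\Delta\pm i(\lambda-r\d_r)$ multiplies $e^{\pm ikr^2/2}r^z$ by
\[
 k(1-k)r^2\pm i\big(k(2z+m)+\lambda-z\big)+z(z+m-2)r^{-2}.
\]
It can therefore be inverted formally without raising the order, the only free
coefficients being those of $r^\lambda$ and $e^{\pm ir^2/2}r^{-m-\lambda}$. If
$Q$ has order $-a$, then $F(Q)$ has order $-a-2$. Hence \eqref{eq:Q} has a unique
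formal solution $cr^\nu+Ke^{\pm ir^2/2}r^{-m-\nu}+\cdots$ for each $(c,K)$. The
omitted terms have order $\le-a-2$, and do not oscillate if $K=0$.

To pass to true solutions, consider a finite system
\[
 f''+\Big(\frac{m-1}r\mp ir\Big)f'=\mathcal V(r)f+g,
\]
with $\mathcal V$ bounded and real-linear. The pair
$Y=(f\pm if'/r,\ e^{\mp ir^2/2}f'/r)$ satisfies $|Y'|\le C(|Y|+|g|)/r$. So if
$g=\O(r^{-N})$ with $N>C$, integration from infinity gives exactly one solution
with $Y=\O(r^{-N})$. Apply this, with a contraction in the nonlinear case, to the
remainder of a truncated series. We find that \emph{every formal solution of
\eqref{eq:Q}, or of the linear systems met below, is the expansion of exactly
one solution near infinity}. This solution depends continuously, or
holomorphically, on the parameters when the series and the equation do.

\subsection{A linear matching problem}
With $z=r^2/2$ and $M=m/2$, \eqref{eq:Q} reads
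\begin{equation}\label{eq:f}
 zf''+(M\mp iz)f'\mp(b+ia/2)f=F(f).
\end{equation}
The \emph{free equation} is obtained by replacing $a$ and $F$ by zero. For the
lower sign, its non-oscillating solution is the Tricomi function
$H_b(z)=U(-ib,M,-iz)$ \cite[Ch.~13]{DLMF}.

\begin{lemma}\label{lem:match}
If $m=12$ or $m$ is large, there is an open set
$\mathcal D\Subset\,]0,2[\,\times\,]1,\infty[$ such that $(b,Z)\mapsto H_b'(Z)$
does not vanish on $\d\mathcal D$ and has non-zero degree on $\mathcal D$.
\end{lemma}

\begin{proof}
For $m=12$, part (1) of the proposition ``Free matching'' in \cite[\S2]{OAI}
states the following, for a closed disc of radius $10^{-8}$ centred near
$(0.3348,2.7051)$. On this disc $H_b(Z)\ne0$, and $H_b'(Z)/H_b(Z)$ has no zero on
the boundary and has degree $-1$. This gives the lemma.

In general, $H_b'(Z)=bU(1-ib,M+1,-iZ)=bI/\Gamma(1-ib)$, where
\[
 I=\int_0^{i\infty}e^{iZ\tau}\tau^{-ib}(1+\tau)^{M-1+ib}d\tau .
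\]
Deform the path into $[0,-1]\cup(-1+i\R_+)$:
\[
 I=-e^{\pi b}\int_0^1e^{-iZ\tau}\tau^{-ib}(1-\tau)^{M-1+ib}d\tau
 +i^{M+ib}e^{-iZ}\int_0^\infty e^{-Z\tau}\tau^{M-1+ib}(i\tau-1)^{-ib}d\tau.
\]
Let $Z=\Gamma(M+1)^{1/M}+Z'$ and $b=1+b'/\log M$, with $(b',Z')$ bounded and
$M\to\infty$. Then $Z/M\to1/e$. After rescaling $\tau$ by $M$, dominated
convergence shows that the first term is $M^{ib-1}(C_1+o(1))$, with
$C_1=-e^\pi\Gamma(1-i)(1+i/e)^{i-1}$. The measure $e^{-Z\tau}\tau^{M-1}d\tau$
concentrates at $\tau=e$, so the second term is
$i^Me^{-iZ}\Gamma(M)Z^{-M}(C_2+o(1))$ with $C_2\ne0$. Therefore
\[
 M^{1-ib}I=C_1+C_2c_Me^{-(e+i)Z'-ib'}+o(1),\qquad|c_M|=1.
\]
The exponent is an invertible real-linear function of $(b',Z')$. The main term
thus has a non-degenerate zero in a fixed bounded set, and a small disc around it
has the required properties.
\end{proof}

\subsection{The backward profile}
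For the free equation with the lower sign,
\begin{equation}\label{eq:lyap}
 \big(b|f|^2+z|f'|^2\big)'=-(m-1)|f'|^2.
\end{equation}
Let $Z_1=1+\sup_{\mathcal D}Z$. If $H_b'(Z)=0$, then $H_b(Z)\ne0$, and
\eqref{eq:lyap} gives $\sup_{z\ge Z_1}|H_b(z)|<|H_b(Z)|$. Shrink $\mathcal D$
around the zero set and choose $\delta>0$ small. Then for
$(b,Z)\in\overline{\mathcal D}$ and $\xi\in\C$, $|\xi|\le\delta$, the function
$h=(1+\xi)H_b/H_b(Z)$ satisfies $|h|\le1-3\delta$ on $[Z_1,\infty[$. Write
$h\sim cr^{2ib}$, so that $0<|c|\le1-3\delta$. Let $f_{\rm ext}\sim cr^\nu$ be
the non-oscillating solution of \eqref{eq:f}. As $\si\to\infty$, $F$ and each of
its derivatives tend to zero on the disc of radius $1-\delta$. The construction
of \S\ref{sec:infty} is therefore uniform in $\si$, and $f_{\rm ext}\to h$ in
$C^1_{\rm loc}([Z_1,\infty[)$, uniformly in the parameters.

Next, let $f$ be the solution of \eqref{eq:f} which is regular at $0$, with
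$f(0)=(\tau b)^{a/2}$, $\tau\in[1/2,2]$. With $\rho=|f|$, $P=\rho^{2\si}$ and
$w=\IM(f'/f)$, we have
\[
 \big(z^M\rho^2(1+2w)\big)'=(M-a)z^{M-1}\rho^2\quad;\quad
 (z^M\rho')'=z^{M-1}\rho\,\big(P-b+zw(1+w)\big).
\]
The first identity gives $w=\O(a+\sup_{[0,z]}|\rho-1|)$. So for a fixed
$\delta'>0$, we have $|zw(1+w)|\le b/4$ as long as $|\rho-1|\le\delta'$ and
$z\le Z_1$. In this range, once $P$ has reached $b/2$, the second identity gives
$(z^M\rho')'\le-bz^{M-1}\rho/4$, hence $\rho'<0$. Likewise $\rho'>0$ once $P$ has
reached $2b$. Thus $P$ can only leave $]b/4,3b[$ transversally.

Let $\zeta(\tau,b)$ be the exit point if $P$ exits through $b/4$ before $Z_1$,
and let $\zeta=Z_1$ otherwise. Then $\zeta$ is continuous, $\zeta(1/2,b)=\O(a)$,
and $\zeta(2,b)=Z_1$.

Suppose that $\zeta(\tau,b)=Z$, and rotate $f$ so that $f(Z)>0$. On $[0,Z]$ we
have $\rho=1+\O(a)$ and $w=\O(a)$. Since $\rho''$ is bounded on $[1/2,Z]$, we get
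$(f,f')(Z)=(1,0)+o(1)$. On a fixed interval to the right of $Z$, the above
inequality shows that $P$ is bounded and tends to zero pointwise. So $f$ converges
there to the free solution with data $(1,0)$ at $Z$. By \eqref{eq:lyap} the latter
has modulus $<1$ on $]Z,Z_1]$, so the convergence holds in $C^1([Z,Z_1])$.
Transport the Cauchy data of $f_{\rm ext}-f$ from $Z_1$ to $Z$ by the free
equation. The result is
\[
 \big(\xi,\ (1+\xi)H_b'(Z)/H_b(Z)\big)+o(1).
\]
Extend the error from the closed set $\{\zeta=Z\}$ to all parameters by Tietze's
theorem, and adjoin the component $\zeta-Z$. We obtain a map on
$[1/2,2]\times\overline{\mathcal D}\times\{|\xi|\le\delta\}$ which is homotopic to
$(\tau-1,\xi,H_b'/H_b)$ without zeros on the boundary. By Lemma~\ref{lem:match} it
has a zero. There $f=f_{\rm ext}$, and this function is $Q_-$.

\subsection{The forward profile}
Take the upper sign in \eqref{eq:Q}, and first drop $F$. Let $Q_1\sim r^\nu$ be
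the regular solution, a multiple of ${}_1F_1(-\nu/2;M;iz)$. Let
$Q_2\sim e^{ir^2/2}r^{-m-\nu}$ be the recessive one.

We claim that $|Q_1|\le1$ when $a=0$. Set $w=bQ_1/\d_zQ_1$ and
$\Omega=w+iz-(M-1)-ib$. Then $\Omega(0)=1-ib$ and
$z\Omega'=iz\Omega+(M-1+ib+\Omega)(1-ib-\Omega)$, so
\[
 \frac z2\big(|\Omega|^2\big)'=\big(M-1+b^2-|\Omega|^2\big)\RE\Omega
 -(M-2)\big(b\IM\Omega+|\Omega|^2\big).
\]
The right side is negative on the circle $|\Omega|^2=M-1+b^2$, so $\Omega$ stays
inside it. As $M\ge6$ and $b<2$, this gives $\RE w>0$. Hence $|Q_1|$ increases to
its limit $1$, which proves the claim.

By continuity in $a$, we get $|cQ_1|\le(1-2\delta)\<r\>^{-a}$ for large $\si$. The
Wronskian of $Q_1,Q_2$ is $ie^{ir^2/2}r^{1-m}$. The Green operator built from
these two solutions is therefore bounded on $\<r\>^{-2-a}L^\infty$, uniformly in
$a$. A contraction yields a regular solution $Q_+=cQ_1+\O(\<r\>^{-2-a})$ of
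\eqref{eq:Q} with $|Q_+|\le(1-\delta)\<r\>^{-a}$.

Let $Q_{c,K}$ be the solution near infinity given by \S\ref{sec:infty}. The
difference $f=Q_+-Q_{c,K}$ solves the linear equation with a potential
$\O(r^{-2})$. For $(f+if'/r,f'/r)$, after a change of unknown
${\rm Id}+\O(r^{-2})$, the matrix of the system is
${\rm diag}(\nu/r,\,ir-(m+\nu)/r)+\O(r^{-3})$. By Levinson's theorem
\cite{Eastham}, either $f=0$, or $f$ is equivalent to a non-zero multiple of
$r^\nu$ or of $Q_2$. Applied to $Q_{c,0}$, this defines $K$ by
$Q_+-Q_{c,0}=(K+o(1))Q_2$. Applied again, it gives $Q_+=Q_{c,K}$.

Suppose that $K=0$, and let $k=\lfloor m/2\rfloor+1$. Then
$\nabla^kQ_+\in H^\infty\setminus\{0\}$, and $\|\nabla^kU_0^+(t)\|_{L^2}$ is a
multiple of $t^{(m/2-k-a)/2}$. By the energy and Gagliardo--Nirenberg
inequalities, its logarithmic derivative is at most
$C\si^k(1-\delta)^{2\si}/t$ in modulus. This is impossible for large $\si$, and
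Proposition~\ref{prop:profile} is proved.

\section{The limiting equation}\label{sec:limit}

In this section $y=(y_1,y')\in\R^2\times\R^{n-2}$, and $(r,\theta)$ are the polar
coordinates of $y_1$ only.

\subsection{Linear estimates}
The kernel of $e^{i\tau\Delta/2}(1-\Delta)^{-n}$ is $\O((1+|\tau|+|y|)^{-m})$.
With $f^\sharp=\sup_s|(1-\Delta)^nf|$, we infer
\begin{equation}\label{eq:kernel}
 \int_{-\infty}^s(s-s')^j\big|e^{i(s-s')\Delta/2}f(s')\big|ds'
 \lesssim\<\cdot\>^{1+j-m}*f^\sharp,\qquad j=0,1.
\end{equation}
On $\R^2$, in the sector $e^{\pm i\ell\theta}$ with $\ell\ge L$, the resolvent
$(-\Delta-k^2)^{-1}$ has the kernel
$G_\ell=\frac{i\pi}2J_\ell(kr_<)H^{(1)}_\ell(kr_>)$ with respect to $r'dr'$. Here
$r_<=\min(r,r')$ and $r_>=\max(r,r')$. We have
\begin{equation}\label{eq:green}
 |G_\ell|\lesssim L^{-2/3}(r_</r_>)^{1/2},\qquad\IM k\ge0.
\end{equation}
Indeed, $x|H^{(1)}_\ell(x)|^2$ decreases on $\R_+$ \cite[\S13.74]{Watson}, and the
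uniform Airy asymptotics \cite[\S10.20]{DLMF} give
$|J_\ell H^{(1)}_\ell|\lesssim\ell^{-2/3}$. This proves \eqref{eq:green} for real
$k$, and the maximum principle does the rest. The same asymptotics give
\begin{equation}\label{eq:airy}
 \ell^{1/3}|J_\ell(\ell+\ell^{1/3}\xi)|\lesssim\<\xi\>^{-1/4}\quad;\quad
 \ell^{1/3}J_\ell(\ell+\ell^{1/3}\xi)\to2^{1/3}{\rm Ai}(-2^{1/3}\xi),
\end{equation}
for positive arguments, the convergence being locally uniform as
$\ell\to\infty$.

\subsection{An unstable averaged problem}
The incoming wave will concentrate on thin cylinders $r\approx r_j$, with the
profile
\[
 h(\xi,\phi,\theta',\theta'')=g_1(\xi)e^{-i\phi}\cos\theta'
 +g_2(\xi)e^{-2i\phi}\cos\theta'',\quad
 g_k(\xi)=(2/\sqrt k)^{1/3}{\rm Ai}\big(-(2k)^{1/3}\xi\big).
\]
Let $[\,\cdot\,]$ denote the integral in $\xi$ of the mean in the three angles.
Then
\[
 [F'(h)]w=a_0(w+\kappa\bar w),\qquad a_0=(\si+1)\big[|h|^{2\si}\big],\quad
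 a_0\kappa=\si\big[h^{\si+1}\bar h^{\si-1}\big].
\]
In the expansion of the last bracket, only even powers of $g_1$ and $g_2$
survive, so all terms are non-negative. The term $g_1^{2\si-2}g_2^2$ in which both
factors $g_2$ come from $\bar h$ is independent of $\phi$. Hence $0<\kappa<1$.
This is the parametric resonance.

Let $D={\rm diag}(1+\kappa,1-\kappa)$ and
$\mathbf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For a
measure $\mathfrak a$, consider
\[
 T_{\mathfrak a}(\lambda)=-\tfrac12\Delta-\om+\lambda\mathbf J+\mathfrak aD\ :\
 H^1(\R^n;\C^2)\to H^{-1}(\R^n;\C^2).
\]
For $\RE\lambda>0$, $T_0(\lambda)$ is invertible. We call a holomorphic family of
operators \emph{singular} on a closed disc if it is invertible on the boundary but
not on the whole disc. By the maximum principle applied to the inverse, this
property is stable under small perturbations in norm. For
$R'\in\,]0,\infty[^{m-1}$, set $e_{R'}(y')=\prod_{j\ge2}J_0(R_j|y_j|)$.

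\begin{lemma}\label{lem:cavity}
There exist $\om>0$, finitely many distinct radii $r_j>0$, and finite real linear
combinations $\chi_j$ of the functions $e_{R'}$, such that for
\[
 \mathfrak a=\sum_j\delta(r-r_j)\chi_j(y')^{2\si},
\]
the family $T_{\mathfrak a}$ is singular on a disc contained in $\{\RE\lambda>0\}$.
\end{lemma}

\begin{proof}
Let $\om-1$ be the first Dirichlet eigenvalue of $-\frac12\Delta$ in the unit
ball. Start with $\mathfrak a_\Lambda=\mathbf 1_{|y|<1}+\Lambda\mathbf 1_{1<|y|<2}$,
and let $S_\Lambda=(1-\frac12\Delta+\mathfrak a_\Lambda D)^{-1}$. As
$\Lambda\to\infty$, $S_\Lambda$ decreases strongly to the corresponding Dirichlet
resolvent $S_\infty$ on the complement of the shell. Since $S_0-S_\infty$ is
compact, the convergence holds in norm.

The operator $T_{\mathfrak a_\Lambda}(\lambda)$ is invertible if and only if
$1+S_\Lambda(\lambda\mathbf J-\om-1)$ is invertible on $L^2$. For $\Lambda=\infty$,
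the part of this operator outside the unit ball is invertible when $\RE\lambda>0$.
The part inside fails to be invertible on a discrete set. This set contains
$\lambda=\kappa$, because the first Dirichlet mode gives the determinant
$\lambda^2-\kappa^2$. So $T_{\mathfrak a_\Lambda}$ is singular on a small disc
around $\kappa$ when $\Lambda$ is large.

We now make three approximations in the norm $H^1\to H^{-1}$. First, approximate
$\mathfrak a_\Lambda$ in $L^{n/2}$ by a smooth non-negative function of
$(|y_1|,\dots,|y_m|)$, compactly supported in $\{r>0\}$. Second, replace this
function by a Riemann sum in $r$. This is allowed since a product of two $H^1$
functions lies in $W^{1,1}$. Third, approximate the $2\si$-th roots of the
coefficients uniformly by combinations of the $e_{R'}$. These combinations are
dense among the $\T^{m-1}$-invariant functions of $C_0(\R^{n-2})$, because an
invariant finite measure which annihilates them has zero Fourier transform.
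\end{proof}

Note that $\mathfrak a$ is compact from $H^1$ to $H^{-1}$, so that
$T_{\mathfrak a}(\lambda)$ is Fredholm of index zero.

\subsection{The periodic solution}
Let $N$ be large, and set $\mu=N^2/2$, $L=\lfloor N^{1/4}\rfloor$,
$A=N^{1/(3\si)}$. For $k=1,2$, let $\ell_{jk}$ be an odd multiple of $L$ closest to
$\sqrt kNr_j$. Write $\chi_j=\sum_qc_{jq}e_{R'_{jq}}$, define $A_j>0$ by
$a_0A_j^{2\si}r_j^{(1-2\si)/3}=1$, and consider
\begin{equation}\label{eq:target}
 AN^{1/3}\sum_{j,k,q}A_jc_{jq}\,e^{-i(\om+k\mu)s}\cos(\ell_{jk}\theta)\,
 J_{\ell_{jk}}\Big(r\sqrt{2\om+kN^2-|R'_{jq}|^2}\Big)e_{R'_{jq}}(y').
\end{equation}
This is a sum of a fixed number of terms $c'B_{R,\ell}$, for which
$|\gamma(R)|\approx N^{1-m+a}\to0$. Replace each of them by
$\lfloor|c'|/|\gamma(R)|\rfloor$ terms $\alpha\gamma(\tilde R)B_{\tilde R,\ell}$.
Here $\alpha\gamma(\tilde R)$ has the argument of $c'$, and the vectors $\tilde R$
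are pairwise non-proportional, with $|\tilde R|=|R|$. If they are close enough to
$R$, we obtain a configuration whose incoming wave
$V_{\rm in}=e^{-i\om s}\Phi_{\rm in}(\mu s,y)$ differs from \eqref{eq:target} by at
most $1$.

Let $\mathcal A$ be the algebra of functions of
$(\phi,\theta,y')\in\T^2\times\R^{n-2}$ whose Fourier transform is a finite
measure. Since $L\ll N^{1/3}$, \eqref{eq:airy} gives
\[
 \|\Phi_{\rm in}(r)\|_{\mathcal A}\lesssim Ae(r),\quad
 |\Phi_{\rm in}|\lesssim Ae(r)\<y'\>^{-1/2},\qquad
 e(r)=\sum_j\<N^{2/3}(r-r_j)\>^{-1/4},
\]
uniformly in $N$. Let $v(r)=N^{2/3}e(r)^{2\si}+N^{-1}\<r\>^{-\si}$. Then
$\int\<r\>^{1/2}v\,rdr\lesssim1$.

Let $\mathcal G$ act on the mode $e^{-ik\phi+i\ell\theta+i\eta\cdot y'}$ as the
planar operator $-2(-\Delta-2\om-2k\mu+|\eta|^2-i0)^{-1}$. For $L$-odd $f$,
\eqref{eq:green} yields
\begin{equation}\label{eq:G}
 \|\mathcal Gf(r)\|\lesssim N^{-1/6}\<r\>^{-1/2}\int\<r'\>^{1/2}\|f(r')\|\,r'dr',
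\end{equation}
where the norm is that of $\mathcal A$, or that of $L^2(d\phi\,d\theta\,dy')$.
Consider the set of $L$-odd $W$ with
$\|W(r)\|_{\mathcal A}\le AN^{-1/7}\<r\>^{-1/2}$. On this set
$\|\Phi_{\rm in}+W\|_{\mathcal A}^{2\si}\lesssim v$. So for large $N$, the map
$W\mapsto\mathcal GF(\Phi_{\rm in}+W)$ is a contraction of this set. Let $W$ be its
fixed point, and $\Phi=\Phi_{\rm in}+W$.

Take $\varrho^2=Cv+\<r\>^{-3}$. After a Fourier transform in $(\theta,y')$,
\eqref{eq:green} bounds the norm in Theorem~\ref{theo:limit}(2) by
$CL^{-2/3}\int\varrho^2rdr\lesssim N^{-1/6}$. This proves (2).

We prove (1) for fixed $N$. Taking difference quotients in the fixed point
equation shows inductively that
$\|\d_\phi^jW(r)\|_{\mathcal A}\lesssim\<r\>^{-1/2}$. The function $\Psi$ solves
$\frac12\Delta\Psi=F(\Psi)-i\d_s\Psi$, so by elliptic regularity all its
derivatives are bounded. Next,
$|F(\Phi_{\rm in}+W)|\lesssim|\Phi_{\rm in}|^{2\si+1}+v|W|$, and the $L^2$ version
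of \eqref{eq:G}, applied to the Picard iterates, gives
$\|W(r)\|_{L^2}\lesssim\<r\>^{-1/2}$. Hence $\Phi\in L^{3n}(\T\times\R^n)$.

By interpolation, each derivative of $\Phi$ at $y$ is
$\O(\|\Phi\|^{1/2}_{L^{3n}(\T\times B(y,1))})$. So
$\mathfrak m(\rho)=\sup_{|y|\ge\rho}|\Phi|$ tends to zero,
$F(\Psi)^\sharp\in L^1$, and
$\int_{|y|\ge\rho+1}F(\Psi)^\sharp\lesssim\mathfrak m(\rho)^2$. Insert a factor
$e^{-\epsilon(s-s')}$ in $\Ret$ and let $\epsilon\to0$. We find
$\Psi=V_{\rm in}+\Ret F(\Psi)$. Now \eqref{eq:kernel} gives
\[
 \mathfrak m(2\rho+2)\lesssim\rho^{-1/2}+\mathfrak m(\rho)^2,
\]
hence $\mathfrak m(\rho)\lesssim\rho^{-1/2}$. All the derivatives of $F(\Psi)$ are
then $\O(\<y\>^{-\si/2})$, and (1) follows from \eqref{eq:kernel}.

\subsection{Instability}
Identify $\C$ with $\R^2$, view $\mathbf A=F'(\Phi)$ as a matrix, and complexify.
Then $e^{\lambda s}f(\mu s,y)$ solves \eqref{eq:lin} if
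\begin{equation}\label{eq:floquet}
 \big(T_0(\lambda)+\mu\mathbf J\d_\phi+\mathbf A\big)f=0.
\end{equation}
We let $N\to\infty$, with $\lambda$ in the disc of Lemma~\ref{lem:cavity}. Let
$\Pi$ denote the mean in $\phi$.

\emph{Step 1: $\Pi\mathbf A\to\mathfrak aD$ in the norm $H^1\to H^{-1}$.}
For $r=r_j+N^{-2/3}\xi$ and bounded $\xi$, \eqref{eq:airy} gives, uniformly,
\[
 A^{-1}\Phi=A_jr_j^{-1/3}\chi_j(y')\,
 h\big(r_j^{-1/3}\xi,\phi,\ell_{j1}\theta,\ell_{j2}\theta\big)+o(1).
\]
Since $|\mathbf A|\lesssim v$, the trace theorem shows that the region where
$|\xi|$ is large for every $j$ contributes little. The traces of an $H^1$ function
are H\"older continuous in $r$ with values in $L^2$. So we may replace
$\Pi\mathbf A$ near $r_j$ by $\delta(r-r_j)$ times its integral in $r$. Up to
$o(1)$, this integral is $\chi_j^{2\si}$ times a fixed trigonometric polynomial in
$(\ell_{j1}\theta,\ell_{j2}\theta)$. By the choice of $A$ and $A_j$, its constant
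term is $D$. The other terms have frequencies in $\theta$ tending to infinity,
because $\ell_{j2}/\ell_{j1}\to\sqrt2$ is irrational. They contribute $o(1)$, since
traces are bounded in $H^{1/2}$.

\emph{Step 2: the other harmonics are negligible.}
Write $\mathbf A=p\,\mathbf B\,p$, where $p=v^{1/2}\<y'\>^{-1}+N^{-1/2}$. The matrix
$\mathbf B$ and the map $p:H^1\to L^2$ are uniformly bounded. We claim that
\[
 \Gamma(\lambda)=p\,\big(T_0(\lambda)+\mu\mathbf J\d_\phi\big)^{-1}(1-\Pi)\,p
\]
tends to zero in norm on $L^2(\T\times\R^n)$. Diagonalizing $\mathbf J$ and
$\d_\phi$, we have to consider $p\,(-\frac12\Delta-z)^{-1}p$ with
$|\IM z|=\RE\lambda$ and $|z|\gtrsim\mu$.

The kernel of the planar resolvent $(-\Delta-\zeta)^{-1}$ is
$\O(|\zeta|^{-1/4}|y_1-\tilde y_1|^{-1/2})$. Schur's test gives
$\|v^{1/2}(-\Delta-\zeta)^{-1}v^{1/2}\|\lesssim|\zeta|^{-1/4}$. The contribution of
$v^{1/2}\<y'\>^{-1}$ on both sides is thus at most
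\[
 C\,\big\|\,|2z+\Delta_{y'}|^{-1/8}\<y'\>^{-1}\big\|^2_{L^2\to L^2}.
\]
This tends to zero. Indeed the multiplier is bounded, and is small outside a
spherical shell of vanishing thickness, on which a function bounded in $H^1$ has
vanishing mass. The terms containing $N^{-1/2}$ also tend to zero, since
$v^{1/2}(-\frac12\Delta-z)^{-1}$ is bounded by the resolvent identity.

\emph{Conclusion.} The holomorphic family
$T_0(\lambda)+p\,\Pi(1+\mathbf B\Gamma)^{-1}\mathbf Bp$ converges to
$T_{\mathfrak a}(\lambda)$. For large $N$ it is singular and Fredholm of index
zero, so it has a null vector $f_0\ne0$ for some $\lambda$ with $\RE\lambda>0$. Then
\[
 f=f_0-(T_0+\mu\mathbf J\d_\phi)^{-1}(1-\Pi)\,p\,(1+\mathbf B\Gamma)^{-1}\mathbf Bpf_0
\]
is a non-zero solution of \eqref{eq:floquet} in $L^2(\T\times\R^n)$. So
$e^{2\pi\lambda/\mu}$ is an eigenvalue of $\mathbf U$, and
Theorem~\ref{theo:limit} is proved.

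\section{Blow-up on tori}\label{sec:tori}

The configuration is now fixed. Let $\mathcal P$ be the set of all points
$(\pm R_1,\dots,\pm R_m)$. Choose $d>0$ so small that the balls $B(P,5d)$,
$P\in\mathcal P$, are disjoint and avoid the coordinate hyperplanes. We also
require $\prod(R_j/r_j)^{1/2}\le1+\delta/4$ for $|r-R|\le2d$. Let $\chi$ be a
smooth function on $\R_+$, equal to $1$ on $[0,d]$ and supported in $[0,2d[$. We
write $\chi(X)=\chi(|X|)$.

Near the torus $(R,\ell,\alpha)$, we \emph{lift} a function $v(t,X)$ to
$\alpha e^{i\ell\cdot\theta}\prod(R_j/r_j)^{1/2}\,v(t,r-R)$. The equation becomes
\[
 \mathcal N(v):=i\d_tv+\tfrac12\Delta v-g_0(X)v-g_1(X)F(v)=0,
\]
where $g_0=\sum(\ell_j^2-\frac14)/(2r_j^2)$ and $g_1=\prod(R_j/r_j)^\si$. These
functions are smooth, and $g_1(0)=1$. We set $\rho=(|t|+|X|^2)^{1/2}$.

\subsection{Formal solutions}
We seek $v\sim\sum_{j\ge0}U_j^\pm$ for $\pm t>0$, with
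\[
 U_j^\pm=|t|^{(\nu+j)/2}f_j^\pm\big(\log|t|,X/\sqrt{|t|}\big).
\]
Each $f_j^\pm$ is to be a polynomial in $\tau=\log|t|$. Its coefficients are smooth
functions on $\R^m$, involving finitely many spherical harmonics, and having
expansions at infinity. In this subsection $r=|X|/\sqrt{|t|}$. Taylor expansion of
$g_0$ and $g_1$ leads to
\begin{equation}\label{eq:fj}
 \Delta f_j\pm i(\nu+j+2\d_\tau-r\d_r)f_j-2F'(Q_\pm)f_j=G_j,\qquad j\ge1,
\end{equation}
where $G_j$ is a polynomial in $X/\sqrt{|t|}$, in $f_0,\dots,f_{j-1}$ and in their
conjugates. If $f_k$ has order $\le k-a$ for $k<j$, then $G_j$ has order
$\le j-a-2$.

\begin{lemma}\label{lem:formal}
The equations \eqref{eq:fj} have solutions with the following properties.
\begin{enumerate}
\item The expansion of $f_j^-$ is non-oscillating. In the variables $(t,X)$ it is a
Taylor series in $t$, so that $U_j^-$ is smooth on $\{t\le0\}\setminus\{0\}$, and
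$|\d_t^k\d_X^\beta U_j^-|\lesssim\rho^{(j-a-2k-|\beta|)-}$.
\item The expansions of $f_j^+$ and $f_j^-$ have the same terms of order $j-a$. All
the other terms of $f_j^+$ have order $\le j-a-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $j$, and work with one real spherical harmonic.

(1) There is a particular solution which is regular at $0$. There is also one with
the required expansion at infinity, since the equation determines a formal Taylor
series in $t$ from its constant term. We have to match them.

Complexify the homogeneous equation, and replace $j+2\d_\tau$ by $\lambda\in\C$.
There are two independent regular solutions, entire in $\lambda$. There are also
two non-oscillating solutions, with leading powers $r^{\lambda+\nu}$ and
$r^{\lambda+\bar\nu}$. The coefficients of their series are polynomials in
$\lambda$, so they are entire too. Let $\mathbf M(\lambda)$ be the $4\times4$
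matrix of the Cauchy data of these four solutions at $r=1$. It suffices to prove
that $\mathbf M(j+2\d_\tau)$ maps $\C[\tau]^4$ onto itself. A non-zero power series
in $\d_\tau$ is onto on $\C[\tau]$, so by Cramer's rule it is enough that
$\det\mathbf M\not\equiv0$.

Suppose that $\det\mathbf M(\lambda)=0$ for a large negative $\lambda$. Then the
equation linearized at $U_0^-$ has a non-zero $H^\infty$ solution whose $L^2$ norm
is a multiple of $|t|^{(\lambda-a+m/2)/2}$. Since $|F'(U_0^-)|\lesssim1/|t|$, the
$L^2$ estimate bounds $|\lambda|$. This proves (1).

(2) Fix a large bound on the degree in $\tau$. By \S\ref{sec:infty} and a dimension
count, every solution is the sum of a particular solution of order $\le j-a-2$, and
of two homogeneous solutions with leading terms
\[
 r^{\nu+j}P_1(\tau+2\log r)\quad\text{and}\quad
 e^{ir^2/2}r^{-m-\nu-j}P_2(\tau-2\log r),
\]
where $P_1,P_2$ are polynomials. Apart from the first displayed term, everything has
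order $\le j-a-2$. A regular homogeneous solution with $P_1=0$ gives a solution of
the equation linearized at $U_0^+$ which lies in $H^2$ and is $\O(t)$ in $L^2$. As
$|F'(U_0^+)|\le1/(2t)$ for large $\si$, it vanishes by Gronwall's lemma. So the map
from regular homogeneous solutions to $P_1$ is injective, hence bijective, and we
can prescribe $P_1$.
\end{proof}

\subsection{Negative times}
By Borel's lemma, choose $v^-\sim\sum U_j^-$ as $\rho\to0$, with all derivatives,
and multiply it by $\chi(X)$. Then $\mathcal N(v^-)$ is smooth on $\{t\le0\}$ and
flat at the origin. Add to $v^-$ a smooth function vanishing at $t=0$, whose Taylor
coefficients in $t$ are chosen recursively to cancel those of $\mathcal N(v^-)$.
These coefficients are flat at $X=0$ and supported in ${\rm supp}\,\chi$. We obtain
$\mathcal N(v^-)=\O(|t|^\infty)$, with all derivatives. Let $v_0=v^-(0)$.

Let $\psi^-$ be the sum of the lifts over the configuration. Their supports are
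disjoint, and $|\d^\beta\psi^-|\lesssim|t|^{-(a+|\beta|)/2}$. We seek an exact
solution $\psi=\psi^-+h$ with $h(0)=0$. For $k>m$, let
\[
 N_k=\sum_{|\beta|+|\beta'|\le k}|t|^{|\beta|/2}\|x^{\beta'}\d^\beta h\|_{L^2}.
\]
As long as $N_k\le|t|^k$, the energy estimate reads
$|N_k'|\le C_kN_k/|t|+\O(|t|^\infty)$, and the same holds for differences. So we
obtain $h$ near $t=0$ by a contraction for the norm $\sup|t|^{-p}N_k$, with
$p\gg C_k$. By uniqueness and persistence of regularity,
$\psi\in C([-t_0,0[;\Sch)$ for some $t_0>0$. Moreover
$\|\psi(t)\|_{L^\infty}\approx|t|^{-a/2}$. By dominated convergence, $\psi(t)$ tends
in $H^1\cap L^{2\si+2}$ to the sum $\psi(0)$ of the lifts of the functions $v_0$.

\subsection{Positive times}
A function $f(t,x)$, defined for small $t>0$, is \emph{negligible} if
\[
 \big\|\<x\>(x+it\nabla)^\beta f\big\|_{L^2}\lesssim t^{m-1/2},\quad\forall\beta.
\]
A function of $(t,X)$ is negligible if its lift is. As a source term, a negligible
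function becomes $\O(t^{3/2})$ in every $H^k$ in equation \eqref{eq:V}, even after
multiplication by $\<ty\>$.

Let $p_0=m/2-a$ and $\phi=|X|^2/2t$. Let $S(p,q)$ be the class of functions $u$ on
$\{|X|\le2d\}$, supported in $\{|X|^2\ge t\}$, with
$|(t\d_t)^j\d^\beta u|\lesssim t^{p-}\rho^{q-|\beta|}$. Let $\E^q$ be the class of
sums
\[
 u_0+e^{i\phi}u_1+e^{-i\phi}u_{-1}+u_*,
\]
where $u_0\in S(0,q)$, $u_{\pm1}\in S(p_0,q-2p_0)$, and
$|\d_t^j\d^\beta u_*|\lesssim t^{2p_0-}\rho^{q-4p_0}(\rho/t)^{2j+|\beta|}$. We have
$\E^q\E^{q'}\subset\E^{q+q'}$. Truncating the expansion of $f_j^+$ shows that
$U_j^+\in\E^{j-a}$.

\begin{lemma}\label{lem:core}
There is $v^+\in\chi U_0^++\E^{1-a}$, supported in ${\rm supp}\,\chi$, such that
$v^+(t)\to v_0$ in $H^1\cap L^{2\si+2}$ as $t\downarrow0$, and
$\mathcal N(v^+)-e^{i\phi}\mathfrak b$ is negligible. Here $\mathfrak b$ is supported
in $\{d\le|X|\le2d\}$, and
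\begin{equation}\label{eq:b}
 \mathfrak b-\frac it\,(X\cdot\nabla\chi)\,Kt^{m/2+\nu}|X|^{-m-\nu}\in S(p_0,0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\tilde\chi$ be a smooth function of $|X|^2/t$, equal to $0$ on $[0,1]$ and to $1$
on $[2,\infty[$. For a large integer $N$, start with
\[
 v=\chi\sum_{j<N}U_j^++\tilde\chi\Big(v_0-\chi\sum_{j<N}U_j^-(0)\Big).
\]
The last term belongs to $S(0,N-a)$. Say that $v$ is at stage $(p,q)$ if, modulo
negligible terms,
\[
 \mathcal N(v)=e_0+e^{i\phi}(e_1+\mathfrak b)+e^{-i\phi}e_{-1},\qquad
 e_0\in S(p,q),\quad e_{\pm1}\in S(p_0+p,q),
\]
with $\mathfrak b$ as in the statement, and all terms supported in
${\rm supp}\,\chi$.

We have $\mathcal N(\sum_{j<N}U_j^+)\in\E^{N-2-a}$. The commutator $[\Delta,\chi]$
costs a factor $1/t$ on oscillating terms. By Proposition~\ref{prop:profile} and
Lemma~\ref{lem:formal}, every such term except the one containing $K$ has order lower
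by two, and so carries an extra factor $t$. Hence $v$ is at stage $(0,q)$, with $q$ as
large as we please.

To go further, we use
\begin{align*}
 e^{-i\phi}(i\d_t+\tfrac12\Delta)(e^{i\phi}u)&=
 \frac it\Big(t\d_t+X\cdot\nabla+\frac m2\Big)u+\tfrac12\Delta u,\\
 e^{i\phi}(i\d_t+\tfrac12\Delta)(e^{-i\phi}u)&=-\frac{|X|^2}{t^2}u+
 \frac it\Big(t\d_t-X\cdot\nabla-\frac m2\Big)u+\tfrac12\Delta u.
\end{align*}
At stage $(p,q)$, add to $v$ the function
\[
 i\tilde\chi\int_0^te_0\,dt'
 +it\chi e^{i\phi}\int_0^1\lambda^{m/2}e_1(\lambda t,\lambda X)\,d\lambda
 +e^{-i\phi}\frac{t^2}{|X|^2}e_{-1}\ \in\ t^{p+1}\E^q.
\]
For large $q$, the errors due to $\tilde\chi$ and the terms of type $u_*$ are
negligible. The errors due to $\chi$ go into $\mathfrak b$. The nonlinear term changes
by an element of $t^{p+1}\E^{q-2}$. We reach stage $(p+1,q-m-2)$. After $m$ steps,
$e_0$ and $e_{\pm1}$ are negligible.

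For $|X|^2\ge2t$, the component $u_0$ of $v^+$ differs from $v_0$ by a term with the
bounds of $S(1,-2-a)$. Together with the bounds defining $\E^{-a}$, this gives the
convergence to $v_0$.
\end{proof}

Let $\psi_c$ be the sum of the lifts of the functions $v^+$. It is $L$-odd, and
supported in the union $\mathcal T$ of the tubes $\{|r-R|\le2d\}$. For small $t$,
\begin{equation}\label{eq:psic}
 |\psi_c|\le(1-\delta/2)t^{-a/2}\quad;\quad
 |(t\nabla)^\beta\psi_c|\lesssim\min\big(t^{-a/2},t^{0-}\rho^{-a}\big).
\end{equation}

\section{Propagation of the radiation}\label{sec:optics}

The source \eqref{eq:b} emits a wave which crosses the other tubes, and several
caustics. We follow it while switching off its interaction with itself. Let
$\eta=1/(2m)$.

\begin{proposition}\label{prop:optics}
There is an $L$-odd function $u$ such that
\[
 (i\d_t+\tfrac12\Delta)(\psi_c+u)-F(\psi_c+u)+F(u)
\]
is negligible. The function $V_o$ associated to $u$ by \eqref{eq:lens} satisfies, for
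all $\beta$,
\begin{gather}
 |\d^\beta V_o|\lesssim\<y\>^{-1/2}+t^{\eta/3}\quad;\quad
 \|\<ty\>\d^\beta V_o\|_{L^2}\lesssim t^{-m/2-},\label{eq:Vo1}\\
 |\d^\beta(V_o-V_{\rm in})|\lesssim t^{4/5}\quad\text{for }|y|\le t^{-1/5}.
 \label{eq:Vo2}
\end{gather}
\end{proposition}

The potential $F'(\psi_c)$ oscillates too fast for a WKB expansion with smooth
amplitudes. As in \cite{JSS}, we use the algebra $\mathcal FL^1$, on which the free
group and affine changes of variables act isometrically.

A \emph{wave of size $p$} is a finite sum of terms
\[
 e^{i\ell\cdot\theta}e^{\pm i|r-P|^2/2t}g(t,r),\qquad
 \|\d_t^j\d_r^\beta g\|_{\mathcal FL^1(\R^m)}\lesssim
 t^{(p-(2-\eta)j-(1-\eta)|\beta|)-}.
\]
Here $P\in\mathcal P$, and $g$ is supported in a fixed compact subset of
$\{\min r_j\ge2d\}\setminus\{P\}$. The wave is \emph{outgoing} if all signs are $+$. It
is \emph{concentrated} if the amplitudes are supported within $\O(t^\eta)$ of the
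points $R$.

\begin{lemma}\label{lem:duhamel}
Let $f$ be an outgoing wave of size $p>0$, and let
$w=\int_0^te^{i(t-t')\Delta/2}f(t')dt'$. Then
\[
 \|\<x\>(x+it\nabla)^\beta w\|_{L^2}\lesssim t^{(p+1)-}\quad;\quad
 \|w\|_{L^\infty}\lesssim t^{(p+1-m/2)-}.
\]
On $\mathcal T$, $w$ is an outgoing wave of size $p+1$, up to a function whose
derivatives $(t\nabla)^\beta$ are $\O(t^{2m})$.

If $f$ is concentrated, the $L^\infty$ bound gains a factor $t^{\eta/2}$. So do the
amplitudes of $w$ after multiplication by $\chi((r-R)/t^{\eta/2})$. Moreover
$w=\O(t^\infty)$ in a fixed neighbourhood of $x=0$.
\end{lemma}

We prove the proposition first.

\begin{proof}[Proof of Proposition~\ref{prop:optics}]
\emph{The main term.} For each torus, with $z=z(R,\vartheta)$, consider
\[
 \frac{\alpha KR_1\cdots R_m}{(2\pi i)^{m/2}}\int_{\T^m}
 e^{i|x-z|^2/2t+i\ell\cdot\vartheta}\big(1-\chi(x-z)\big)
 \sum_{k=0}^m\frac{c_k\,t^{\nu+k}}{|x-z|^{m+\nu+2k}}\,d\vartheta,
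\]
and let $u^0$ be the sum of these functions. We take $c_0=1$. The operator
$t\d_t+(x-z)\cdot\nabla+m$ multiplies the $k$-th term of the sum by $-k$. So we can
choose the $c_k$ in such a way that $(i\d_t+\frac12\Delta)u^0$ is negligible, apart
from the terms where $\chi$ is differentiated. Those are supported in $\mathcal T$.

We have $|x-z|^2=|r-R|^2+2\sum r_jR_j(1-\cos(\theta_j-\vartheta_j))$. By stationary
phase, $u^0$ is on $\mathcal T$ an outgoing wave of size $p_0$, modulo $\O(t^\infty)$.
The critical point $\vartheta=\theta$ contributes the factor
$\prod(2\pi it/r_jR_j)^{1/2}$. The leading term of $(i\d_t+\frac12\Delta)u^0$
therefore cancels that of \eqref{eq:b}. Hence
$(i\d_t+\frac12\Delta)(\psi_c+u^0)-F(\psi_c)$ is a wave of size $p_0$, modulo
negligible terms.

Let $V^0$ correspond to $u^0$. In the variables $(s,y)$ the phase is
$-|R|^2s/2-y\cdot z$. Van der Corput's lemma in each $\vartheta_j$ gives
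\[
 |\d^\beta V^0|\lesssim\<ty\>^{a-m}\prod_j\<y_j\>^{-1/2}.
\]
For small $|ty|$, the amplitude is $|R|^{-m-\nu}+\O(t\<y\>)$, so that
$\d^\beta(V^0-V_{\rm in})=\O(t\<y\>)$. Thus $V^0$ satisfies
\eqref{eq:Vo1}--\eqref{eq:Vo2}.

\emph{The potential.} Let $u_0$ be the non-oscillating component of $v^+$. Define
$\tilde\psi_c$ like $\psi_c$, with $v^+$ replaced by
$u_0+\chi(X/t^\eta)(v^+-u_0)$. The difference $F'(\psi_c)-F'(\tilde\psi_c)$ is
$\O(t^{p_0-}\rho^{-2-2p_0})$, and is supported in $\rho\gtrsim t^\eta$. Its product
with a wave of size $p_0$ is $\O(t^{(2p_0-\eta(m/2+2))-})$ in $L^2$, and likewise
with derivatives $t\nabla$. So this product is negligible.

Suppose that a function is supported in a ball of radius $\rho$, and that its
derivatives of order $j$ are $\O(\Lambda^j)$, with $\Lambda\rho\ge1$. Then its norm in
$\mathcal FL^1$ is $\O((\Lambda\rho)^{m/2})$. On a dyadic shell in $\rho$, the
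non-oscillating part of $F'(\tilde\psi_c)$ therefore has norm $\O(t^{0-}\rho^{-2})$.
The oscillating part has norm
\[
 \O\big(t^{0-}\rho^{-2}(t/\rho^2)^{p_0}(\rho^2/t)^{m/2}\big)
 =\O\big(t^{0-}\rho^{-2}(\rho^2/t)^a\big).
\]
Summing over the shells, we write $F'(\tilde\psi_c)=\mathcal V_1+\mathcal V_2$. The
coefficients of $\mathcal V_1$ are supported within $\O(t^\eta)$ of the points $R$, and
obey the bounds of an amplitude of size $-1$. Those of $\mathcal V_2$ obey the bounds
of size $-2\eta$.

\emph{Iteration.} Say that $u$ is at stage $q$ if
\[
 (i\d_t+\tfrac12\Delta)(\psi_c+u)-F(\psi_c)-F'(\tilde\psi_c)u
\]
is the sum of a concentrated wave of size $q-1$, a wave of size $q-3\eta$, and a
negligible term. The function $u^0$ is at stage $p_0$.

To remove a term $f$ with the sign $-$, add $t^2|r-P|^{-2}f$ to $u$. The error for
$i\d_t+\frac12\Delta$ has the same support as $f$, and gains $t^\eta$. To remove the
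outgoing terms, add their Duhamel integrals multiplied by $i$. By
Lemma~\ref{lem:duhamel}, the correction is on $\mathcal T$ a wave of size $q$, and of
size $q+\eta/2$ on the support of $\mathcal V_1$. Multiplying it by $\mathcal V_1$ and
$\mathcal V_2$, we see that we have reached stage $q+\eta/2$. After finitely many steps
the error is negligible. All the steps preserve $L$-oddness.

On $\mathcal T$ we have $(t\nabla)^\beta u=\O(t^{p_0-})$. So
$F(\psi_c+u)-F(\psi_c)-F'(\psi_c)u-F(u)$, which is supported in $\mathcal T$, is
$\O(t^{2p_0-}\rho^{-2})$ with these derivatives. It is negligible.

Finally, Lemma~\ref{lem:duhamel} shows that $V_o-V^0$ satisfies the $L^2$ bounds of
\eqref{eq:Vo1}. It also shows that this function is $\O(t^{\eta/2-})$ everywhere, and
$\O(t^{(1-3\eta)-})$ for small $|ty|$. By interpolation with the $L^2$ bounds, the same
holds for its derivatives. Since $3\eta\le1/8$, the proposition follows.
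\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:duhamel}]
The $L^2$ bounds hold because $x+it\nabla$ and $\nabla$ commute with
$i\d_t+\frac12\Delta$.

For the other statements we compare with the free group $\mathbf e(\tau)$ on $\R^m$. Let
$t'=\lambda t$ and $\tau'=\lambda(1-\lambda)t$. Then
\begin{equation}\label{eq:flat}
 \mathbf e(t-t')\big[e^{i|\cdot-P|^2/2t'}g(t')\big](X)
 =\lambda^{m/2}e^{i|X-P|^2/2t}\,\big[\mathbf e(\tau')g(t')\big]\big(P+\lambda(X-P)\big).
\end{equation}
At a distance at least $t'^{\eta/2}$ from ${\rm supp}\,g(t')$, each integration by parts
in the kernel of $\mathbf e(\tau')$ gains $\tau't'^{\eta/2-1}\le\tau'^{\eta/2}$.
Therefore
\begin{equation}\label{eq:local}
 \mathbf e(\tau')g(t')=\O(\tau'^\infty)\ \text{ in that region, with all derivatives.}
\end{equation}

Writing the kernel on $\R^n$ in polar coordinates, with $X=(r_j\cos\vartheta_j)_j$, we get
\begin{equation}\label{eq:A}
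 \big|e^{i\tau\Delta/2}(e^{i\ell\cdot\theta}f)\big|\lesssim\tau^{-m/2}\int_{\T^m}
 \big|\mathbf e(\tau)[r_1\cdots r_mf](X)\big|\,d\vartheta .
\end{equation}
Where $\min r_j\ge d$, we can instead apply stationary phase in $\vartheta$ to the
kernel. For any $N$, this gives a finite sum
\begin{equation}\label{eq:B}
 e^{i\tau\Delta/2}(e^{i\ell\cdot\theta}f)=e^{i\ell\cdot\theta}\sum_{\epsilon,\beta}
 c_{\epsilon\beta}\,\tau^{|\beta|}r^{-\beta-\frac12}\,
 \mathbf e(\tau)\big[r^{\frac12-\beta}f\big](\epsilon r)+\O\big(\tau^N\|f\|_{L^1}\big).
\end{equation}
Here $\epsilon\in\{\pm1\}^m$, and powers of $r$ are taken in each coordinate.

Insert \eqref{eq:flat} in \eqref{eq:B}, and integrate with $dt'=t\,d\lambda$. On a
neighbourhood of $\mathcal T$ we obtain the phases $|r-\epsilon P|^2/2t$. Since $g$
vanishes near $P$, \eqref{eq:local} shows that small values of $\lambda$ contribute
$\O(t^\infty)$, and that the amplitude is $\O(t^\infty)$ near $\epsilon P$. For the other
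values of $\lambda$, the invariance of $\mathcal FL^1$ gives the bounds of size $p+1$. The
remainder is $\O(t^N)$, and its derivatives $(t\nabla)^\beta$ are bounded. By
interpolation they are $\O(t^{2m})$ for large $N$.

The $L^\infty$ bound follows from \eqref{eq:B} if $\min r_j\ge d$, with room to spare. If
some $r_j<d$, we use \eqref{eq:A}. For $\lambda$ close to $1$, the $j$-th coordinate of
$P+\lambda(X-P)$ is less than $3d/2$, so \eqref{eq:local} absorbs the factor
$(t-t')^{-m/2}$. For the other values of $\lambda$, this factor is $\O(t^{-m/2})$.

Let $f$ be concentrated. By \eqref{eq:local}, only those $\lambda$ matter for which
$P+\lambda(X-P)$ lies within $\O(t^{\eta/2})$ of some $R\ne P$. They form a set of measure
$\O(t^{\eta/2})$, even when $X$ varies in a ball of radius $\O(t^{\eta/2})$. This gives the
two gains. If $X$ is small there is no such $\lambda$: the vectors $R$ are pairwise
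non-proportional, so the segment $[0,P]$ contains no $R\ne P$.
\end{proof}

\section{End of the proof of Theorem~\ref{theo:main}}\label{sec:end}

\subsection{The focal region}
We complete the proof of Theorem~\ref{theo:reach}. The retarded inverse of $\mathcal L$ is
\[
 \widetilde\Ret f(s)=-i\int_{-\infty}^s(s/s')^{m+\nu}e^{i(s-s')\Delta/2}f(s')\,ds'.
\]
For a large negative $S_0$, set
\[
 |f|_p=\sup_{S\le S_0}|S|^{1/5}\|f\|_{L^p([2S,S];L^2)}\quad;\quad
 \|h\|=|h|_\infty+|\varrho h|_2 .
\]
Theorem~\ref{theo:limit}(2) and Kato's theory of smooth operators \cite{Kato} give the
smoothing estimates with weight $\varrho$ on $L$-odd functions. The constant is
$\O(\sqrt\eps)$ in the homogeneous estimate, and $\O(\eps)$ in the retarded one. Summing
over dyadic intervals, we get for $L$-odd $f$ and $g$
\begin{equation}\label{eq:kato}
 \|\widetilde\Ret(\varrho f+g)\|\le C_0\big(\sqrt\eps\,|f|_2+|g|_1\big),
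\end{equation}
where $C_0$ depends only on $m$.

Let $W=\widetilde\Ret F(\Psi)$. We have $|(s/s')^{m+\nu}-1|\lesssim t(s-s')$. From
\eqref{eq:kernel} and the smoothing estimate,
\begin{equation}\label{eq:W}
 |\d^\beta W|\lesssim\<y\>^{1-m}\quad;\quad
 |\d^\beta(W-\Ret F(\Psi))|\lesssim t\quad;\quad\|W\|_{H^k}\lesssim t^{-1/2}.
\end{equation}
Let $V_c$ correspond to $\psi_c$, and let $V_*=V_c+V_o+W$. By
\eqref{eq:Vo1}--\eqref{eq:Vo2} and \eqref{eq:W}, the function $V_o+W-\Psi$ and its
derivatives are $\O(t^{\eta/3})$ everywhere, and $\O(t^{4/5})$ for $|y|\le t^{-1/5}$. We
may assume $a<\eta/3$. With \eqref{eq:psic}, we obtain for small $t$
\begin{equation}\label{eq:pot}
 |F'(V_*)|\le C_\si\varrho^2+\delta_\si t\quad;\quad
 |\d^\beta V_*|\lesssim\<y\>^{-1/2}+t^{a/2}.
\end{equation}
Here $C_\si$ depends only on $\si$, and $\delta_\si=(2\si+1)(1-\delta/4)^{2\si}$ tends to
zero as $\si\to\infty$.

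By Proposition~\ref{prop:optics}, up to $\O(t^{3/2})$ in $H^k$, the error
$\mathcal LV_*-F(V_*)$ equals
\[
 \big[F(\Psi)-F(V_o+W)\big]+\big[F(V_c+V_o)-F(V_o)-F(V_*)+F(V_o+W)\big].
\]
The first bracket is $\O(t^{4/5}\<y\>^{-\si})$ for $|y|\le t^{-1/5}$. For
$|y|\gtrsim t^{-1/5}$ it is $\O(t^2)$ in $H^k$, by \eqref{eq:Vo1} and since $\si$ is large.

Each monomial in the second bracket contains $V_c$ and $W$. So this bracket is supported in
the image of $\mathcal T$, and is $\O(t^{2-}\rho^{-2}|W|)$, with similar bounds for its
derivatives. On $\{\rho\ge t^{1/12}\}$, the $L^2$ bound on $W$ gives a norm
$\O(t^{4/3-})$. On $\{\rho\le t^{1/12}\}$ we use $|W|\lesssim t^{m-1}$ and
$dy=t^{-2m}dx$. This gives $\O(t^{(1+(m/2-2)/12)-})$, which is also $\O(t^{4/3-})$.
Therefore, for all $k$,
\[
 \mathcal LV_*-F(V_*)=f_1+f_2,\qquad\|\<y\>^2f_1\|_{H^k}\lesssim t^{4/5},\quad
 \|f_2\|_{H^k}\lesssim t^{5/4}.
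\]
By \eqref{eq:kato}, $\|\d^\beta\widetilde\Ret(f_1+f_2)\|\to0$ as $S_0\to-\infty$.

We now solve
\[
 h=\widetilde\Ret\big(F(V_*+h)-F(V_*)-f_1-f_2\big)
\]
among $L$-odd functions. Take $\si$ so large that $C_0\delta_\si\le1/4$, and then $\eps$ so
small that $C_0C_\si\sqrt\eps\le1/4$. By \eqref{eq:kato} and \eqref{eq:pot}, the operator
$\widetilde\Ret F'(V_*)$ has norm at most $1/2$. The derivatives of $F'(V_*)$ are
$\O(\varrho^2+t)$. So this operator has norm at most $3/4$ for the norm
$\sum_{|\beta|\le k}\epsilon^{|\beta|}\|\d^\beta h\|$, if $\epsilon$ is small.

Let $k\ge2m+2$. In a derivative of a term which is at least quadratic in $h$, all the
factors $h$ but one are $\O(t^{1/5})$ in $L^\infty$. The remaining factor is multiplied by
$\O(t^{1/5}\varrho^2+t^{6/5-a/2})$. So we have a contraction on the unit ball when $|S_0|$
is large. By uniqueness and persistence of regularity, $V=V_*+h$ belongs to
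$C(]-\infty,S_0];H^\infty)$, and $\|h\|_{H^k}\lesssim t^{1/5}$ for all $k$. This proves
Theorem~\ref{theo:reach}(1).

Let $\widetilde V$ be as in (2), and let $\tilde h=\widetilde V-V_c-V_o$. Then
$\|\tilde h\|_{H^1}\lesssim t^{-1/2}$, and up to a negligible source,
\[
 \mathcal L\tilde h=F(\widetilde V)-F(V_c+V_o)+F(V_o).
\]
As in \eqref{eq:pot}, the first difference is bounded by $(C\<y\>^{-1}+t)|\tilde h|$ for
small $t$. Also $\|yF(V_o)\|_{L^2}\lesssim1$. With $y_\Lambda=\min(|y|,\Lambda)$, the energy
estimate gives
\[
 \frac d{ds}\|y_\Lambda\tilde h\|_{L^2}\le-\frac{m-2}{|s|}\|y_\Lambda\tilde h\|_{L^2}
 +C|s|^{1/2}.
\]
Integrate from $-\infty$, then let $\Lambda\to\infty$. We get
$\|y\tilde h\|_{L^2}\lesssim t^{-3/2}$. The function $\tilde\psi$ associated to
$\widetilde V$ is therefore continuous in $H^1\cap L^\infty$ for $t>0$. By \eqref{eq:Vo1},
\[
 \|\tilde\psi-\psi_c\|_{L^2}+t\|\nabla(\tilde\psi-\psi_c)\|_{L^2}\lesssim t^{p_0-}
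 \quad;\quad\|\tilde\psi-\psi_c\|_{L^\infty}^{2\si}\lesssim t^{-2}.
\]
So $\tilde\psi-\psi_c\to0$ in $H^1\cap L^{2\si+2}$, and Lemma~\ref{lem:core} ends the proof
of Theorem~\ref{theo:reach}.

\subsection{The unstable manifold}
We now drop the symmetry, and seek solutions $\widetilde V=V+e^{-i\om s}w$ of \eqref{eq:V}.
Let $s_j=2\pi j/\mu$ and $k>m$. The flow gives maps
\[
 w(s_{j+1})=\mathbf Uw(s_j)+E_j(w(s_j)),\qquad E_j(0)=0.
\]
By Theorem~\ref{theo:reach}(1), the Lipschitz constant of $E_j$ on a small ball of $H^k$ is
as small as we please, for $j\le j_0$ and $|j_0|$ large.

The coefficients of \eqref{eq:lin} tend to zero at infinity, with their derivatives. By
local smoothing, $\mathbf U$ is the sum of a unitary operator and a compact one, on $L^2$
and on each $H^k$. Its spectrum outside the closed unit disc consists of isolated
eigenvalues of finite multiplicity. There $\mathbf U-z$ has index zero on all these spaces,
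which are densely embedded in one another. So the generalized eigenspaces do not depend on
$k$.

By Theorem~\ref{theo:limit}(3), we can choose $\Lambda>1$ such that the circle
$|z|=\Lambda$ avoids the spectrum, and the spectral projection $\Pi_u$ on $\{|z|>\Lambda\}$
is non-zero. This projection is real and has finite rank. For a small $\xi$ in its range,
consider
\[
 w_j=\mathbf U^{j-j_0}\xi-\sum_{j\le l<j_0}\mathbf U^{j-l-1}\Pi_uE_l(w_l)
 +\sum_{l<j}\mathbf U^{j-l-1}(1-\Pi_u)E_l(w_l),\qquad j\le j_0.
\]
The right side is a contraction for the norm $\sup\Lambda^{j_0-j}\|w_j\|_{H^k}$. Take
$k=m+1$. We obtain solutions $\widetilde V_\xi$ on $]-\infty,s_{j_0}]$ such that
$\widetilde V_\xi-V$ decays exponentially. They are pairwise distinct, since
$\Pi_uw_{j_0}=\xi$. The same contraction for larger $k$ and $|j_0|$, together with
uniqueness and persistence of regularity, shows that they take values in $H^\infty$.

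By Theorem~\ref{theo:reach}(2), each $\widetilde V_\xi$ continues $\psi$ to a solution in
$C([-t_0,1/|s_{j_0}|];H^1\cap L^{2\si+2})$, which is smooth for $t\ne0$. On each side of
$t=0$ it is continuous in $H^1\cap L^\infty$, so it conserves mass and energy there. By
continuity these quantities are constant on the whole interval. Taking
$\varphi=\psi(-t_0)$ and $T=t_0$ proves Theorem~\ref{theo:main}.

\section{Final remarks}

Any two of our continuations differ by $\O(e^{-c/(t-T)})$ in $L^2$, for some $c>0$. They
cannot be told apart by mass, by energy, or by an asymptotic expansion in powers of $t-T$.
\smallbreak

In \cite{AC}, the lack of finite speed of propagation is pointed out as the obstacle to
working with a fixed datum. Here it is the mechanism. At the blow-up time our solution
vanishes near the origin. Immediately afterwards it has size $(t-T)^{-1/\si}$ there, which
is much larger than its size on the blow-up set.
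\smallbreak

The relation $n=2m$ makes the focal point critical, and the values of $m$ come from
Lemma~\ref{lem:match}. The power has to be large because we use that the forward profile,
and the caustics other than the origin, are almost linear. The proof gives no explicit lower
bound for $\si$. It does not apply as it stands to odd dimensions, or to the low-dimensional
profiles of \cite{BCGS}. In particular, it does not decide whether a smooth datum can lose
uniqueness on $\R^3$.

\begin{thebibliography}{99}

\bibitem{AC} T.~Alazard and R.~Carles, \emph{Loss of regularity for supercritical nonlinear
Schr\"odinger equations}, Math. Ann. \textbf{343} (2009), 397--420.

\bibitem{ABC} D.~Albritton, E.~Bru\'e and M.~Colombo, \emph{Non-uniqueness of Leray solutions
of the forced Navier--Stokes equations}, Ann. of Math. \textbf{196} (2022), 415--455.

\bibitem{BS} J.~L. Bona and J.-C. Saut, \emph{Dispersive blow-up II. Schr\"odinger-type
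equations, optical and oceanic rogue waves}, Chin. Ann. Math. Ser. B \textbf{31} (2010),
793--818.

\bibitem{BW} J.~Bourgain and W.~Wang, \emph{Construction of blowup solutions for the nonlinear
Schr\"odinger equation with critical nonlinearity}, Ann. Scuola Norm. Sup. Pisa \textbf{25}
(1997), 197--215.

\bibitem{BCGS} K.~Buck, A.~Carballeira, J.~G\'omez-Serrano and J.~Shi, \emph{Blow-up for energy
supercritical defocusing nonlinear Schr\"odinger equations in dimensions three, four and five},
arXiv:2609.23685.

\bibitem{CGSS} G.~Cao-Labora, J.~G\'omez-Serrano, J.~Shi and G.~Staffilani, \emph{Non-radial
implosion for the defocusing nonlinear Schr\"odinger equation in $\T^d$ and $\R^d$}, preprint,
2024.

\bibitem{Carles} R.~Carles, \emph{Geometric optics with caustic crossing for some nonlinear
Schr\"odinger equations}, Indiana Univ. Math. J. \textbf{49} (2000), 475--551.

\bibitem{CG} R.~Carles and L.~Gassot, \emph{Pathological set with loss of regularity for
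nonlinear Schr\"odinger equations}, arXiv:2304.10958.

\bibitem{CW} T.~Cazenave and F.~Weissler, \emph{The Cauchy problem for the critical nonlinear
Schr\"odinger equation in $H^s$}, Nonlinear Anal. \textbf{14} (1990), 807--836.

\bibitem{CHS} X.~Chen, J.~Holmer and S.~Shen, \emph{Uniqueness of global weak solutions for the
defocusing energy-critical NLS}, arXiv:2611.14175.

\bibitem{DS} J.~Dahne and V.~\v Sver\'ak, \emph{Non-uniqueness for the complex Ginzburg--Landau
equation}, arXiv:2609.08985.

\bibitem{Eastham} M.~S.~P. Eastham, \emph{The asymptotic solution of linear differential
systems}, Oxford University Press, 1989.

\bibitem{GV} J.~Ginibre and G.~Velo, \emph{The global Cauchy problem for the nonlinear
Schr\"odinger equation revisited}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{2}
(1985), 309--327.

\bibitem{JS} H.~Jia and V.~\v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations
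locally ill-posed in the natural energy space?}, J. Funct. Anal. \textbf{268} (2015),
3734--3766.

\bibitem{JSS} J.-L. Journ\'e, A.~Soffer and C.~D. Sogge, \emph{Decay estimates for Schr\"odinger
operators}, Comm. Pure Appl. Math. \textbf{44} (1991), 573--604.

\bibitem{Kato} T.~Kato, \emph{Wave operators and similarity for some non-selfadjoint operators},
Math. Ann. \textbf{162} (1966), 258--279.

\bibitem{Lebeau} G.~Lebeau, \emph{Perte de r\'egularit\'e pour les \'equations d'ondes
sur-critiques}, Bull. Soc. Math. France \textbf{133} (2005), 145--157.

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel, \emph{On blow up for the
energy super critical defocusing nonlinear Schr\"odinger equations}, Invent. Math. \textbf{227}
(2022), 247--413.

\bibitem{DLMF} F.~W.~J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions},
Cambridge University Press, 2010.

\bibitem{OAI} OpenAI, \emph{Stable self-similar blowup for a supercritical defocusing
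Schr\"odinger equation on the torus}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Raphael} P.~Rapha\"el, \emph{Existence and stability of a solution blowing up on a
sphere for an $L^2$-supercritical nonlinear Schr\"odinger equation}, Duke Math. J. \textbf{134}
(2006), 199--258.

\bibitem{Struwe} M.~Struwe, \emph{On uniqueness and stability for supercritical nonlinear wave
and Schr\"odinger equations}, Int. Math. Res. Not. (2006), Art. ID 76737.

\bibitem{Watson} G.~N. Watson, \emph{A treatise on the theory of Bessel functions}, 2nd ed.,
Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
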